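\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Entropy Gaps for Riemannian Geodesic Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On every closed manifold of dimension at least five we construct a $C^\infty$ Riemannian metric whose geodesic flow has topological entropy $1$ and no ergodic measure with entropy in $(\varepsilon,1)$. Hence Katok's intermediate entropy conjecture fails for geodesic flows. The same metric has barcode entropy at most $\varepsilon$ and is a point of discontinuity of the topological entropy.
\end{abstract}

\maketitle

\section{Introduction}

The {\em topological entropy} $h(g)$ of a $C^\infty$ Riemannian metric $g$ on a closed manifold is that of its geodesic flow on the unit tangent bundle. It is the supremum of the set $\mathcal E(g)$ of entropies of ergodic probability measures. The {\em barcode entropy} $\hbar(g)$ is the growth rate of the number of long bars in the persistent homology of the free loop space (Definition~\ref{def:bar}). It counts closed geodesics in a way that makes sense for degenerate metrics.

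On a surface $h(g)$ is approximated by the entropies of horseshoes, by the work of Katok \cite{kat} (see \cite{ls} for flows). This has three consequences. The set $\mathcal E(g)$ contains $[0,h(g))$. The equality $\hbar(g)=h(g)$ holds, as proved by Ginzburg, G\"urel and Mazzucchelli \cite{ggm}, who also showed that $\hbar(g)\le h(g)$ in all dimensions. Finally, together with the upper semicontinuity proved in \cite{new}, it makes $h(g)$ continuous in the $C^\infty$ topology.

Katok conjectured that smooth systems in every dimension have ergodic measures of all intermediate entropies. This is known, for example, for star flows \cite{lsww}. Recently Lin and Tian \cite{lt} disproved it for diffeomorphisms, on every closed manifold of dimension at least three. Also, \c{C}ineli \cite{cin} found Hamiltonian diffeomorphisms whose barcode entropy is smaller than their topological entropy (see the survey \cite{cggm}), and the entropy of diffeomorphisms has long been known to be discontinuous \cite{mis}. None of these constructions yields a geodesic flow, and to our knowledge each part of the following question has remained open:
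\begin{quotation}
\noindent
{\em In higher dimensions, does Katok's conjecture hold for geodesic flows? Is $\hbar(g)$ always equal to $h(g)$? Is $h(g)$ continuous?}
\end{quotation}
We answer all three parts in the negative.

\begin{theorem}{\em (Main Theorem)}\label{thm:main}
Let $M$ be a closed manifold of dimension $n\ge5$ and let $0<\varepsilon<1$. There is a $C^\infty$ family of Riemannian metrics $g_\lambda$, $0\le\lambda\le1$, on $M$ such that:
\begin{enumerate}
\item $h(g_0)=1$ and $\mathcal E(g_0)\subset[0,\varepsilon]\cup\{1\}$;
\item $\hbar(g_0)\le\varepsilon$ for every field of coefficients;
\item $h(g_\lambda)\le\varepsilon$ for every $\lambda>0$.
\end{enumerate}
\end{theorem}

Averaging an ergodic measure of the time-one map along the flow gives an ergodic measure of the flow with the same entropy. So the time-one map of $g_0$ is a volume-preserving contact diffeomorphism which violates Katok's conjecture.

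As in \cite{lt}, the top entropy will be carried by isolated strictly ergodic sets. The difficulty is that a geodesic flow preserves volume. Geodesics that follow such a set for a long time will typically come back, and repeated visits threaten to create horseshoes of almost full entropy.

We remove this entropy by the idea of Sun, Young and Zhou \cite{syz}, which goes back to Ohno \cite{ohno}. They multiply a vector field by a flat function whose zero every orbit must approach, and the resulting delays destroy the entropy. A geodesic flow cannot be stopped, but one coordinate of a geodesic can. The unit vector field
$$
X=\partial_r+a(z)\,\partial_z
$$
is geodesic for the metric $dr^2+(dz-a(z)\,dr)^2$, whatever the function $a$, and we give $a$ a flat zero. A geodesic whose velocity in the $(r,z)$-plane makes a small angle $d$ with $X$ is then delayed for a time almost of order $d^{-1/2}$. In \cite{syz} it is minimality that forces orbits into the slow region. Here we build a scattering region which releases a geodesic, after a stay of length $\tau$, at an angle $d=O(\tau^{-7/3})$. Since $7/3>2$, every long stay is followed by a much longer delay.

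\section{Preliminaries}

\subsection{Notation}

We write $\Phi_t$ for the geodesic flow on the whole tangent bundle $TM$, which carries the Sasaki metric, and $\pi:TM\to M$ for the projection. The largest absolute value of a sectional curvature at $q\in M$ is denoted by $\kappa(q)$.

Our metrics have the form $g=2P\bar g$ with $P>0$. By the Maupertuis principle, the geodesics of $g$ are, up to parameterization, the solutions of
\begin{equation}\label{eq:newton}
\nabla_t\dot q=\nabla P,\qquad |\dot q|^2=2P,
\end{equation}
where the connection, gradient and norm are those of $\bar g$. We call these solutions {\em trajectories}. Arc length for $g$ along a trajectory is $d\ell=2P\,dt$.

\subsection{Average curvature and expansion}

The next estimate is a form of Manning's bound \cite{man}. It will reduce both of our entropy bounds to a bound on the average of $\kappa$.

\begin{lemma}\label{lem:jacobi}
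For $0<\theta<1$, $v\in TM$ and $T>0$,
$$
\|D\Phi_T(v)\|\le\theta^{-1/2}\exp\left(\frac1{2\sqrt\theta}\int_0^T\big(\theta+|v|^2\kappa(\pi\Phi_tv)\big)\,dt\right).
$$
\end{lemma}

\begin{proof}
A Jacobi field $J$ satisfies $|J''|\le|v|^2\kappa|J|$. Hence $Y=\theta|J|^2+|J'|^2$ satisfies
$$
Y'\le2(\theta+|v|^2\kappa)|J||J'|\le\theta^{-1/2}(\theta+|v|^2\kappa)Y.
$$
Integrate, and use $Y\le|J|^2+|J'|^2\le Y/\theta$.
\end{proof}

\subsection{A thin set of geodesics on the two-torus}

A conformal factor depends only on position. We therefore need an invariant set that can be recognized from its projection to the base.

\begin{lemma}\label{lem:thin}
There are a flat torus $N=\mathbb R^2/\Gamma$, smooth functions $P_0:N\to(0,\frac14]$ and $\rho:N\to[0,1]$, and $h_0>0$ with the following property. Let $K_*$ be the set of unit vectors of the metric $2P_0|dx|^2$ whose geodesics lie entirely in $\rho^{-1}(0)$. Then $K_*$ is nonempty, and every ergodic measure on $K_*$ has entropy $h_0$.
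\end{lemma}

\begin{proof}
Take a metric on the two-torus which contains a pair of pants of curvature $-1$ with geodesic boundary. By uniformization and scaling it has the form $2P_0|dx|^2$ with $P_0\le\frac14$. Its geodesic flow has a transverse homoclinic orbit. The Smale--Birkhoff theorem (see \cite{kh}) gives an embedding $\iota$ of $\{0,1\}^{\mathbb Z}$ in a local cross section, conjugating the shift to an iterate of the return map. For some $\alpha>0$, the image of a cylinder fixing the coordinates $-j,\dots,j$ has diameter $O(e^{-\alpha j})$.

By Grillenberger \cite{gri}, every number in $(0,\log2)$ is the entropy of a minimal, uniquely ergodic subshift of $\{0,1\}^{\mathbb Z}$. Choose such a subshift $\Sigma$ with entropy less than $\alpha/2$. Counting cylinders shows that $\iota(\Sigma)$ has Hausdorff dimension less than $1$. The union $K$ of the orbits through $\iota(\Sigma)$ is compact, and is a finite-to-one factor of a suspension of $\Sigma$ with continuous roof. So $K$ is uniquely ergodic with entropy $h_0>0$. The same holds for the reversed set $-K$. Choose $\rho$ with zero set $\pi(K)$.

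It remains to show that $K_*=K\cup(-K)$. Suppose that a geodesic in $\pi(K)$ is not tangent to $K\cup(-K)$, and take a short open arc of it. The unit vectors based on this arc and transverse to it form a cross section of the flow. The intersection of this section with $K$ is covered by countably many smooth holonomy images of subsets of $\iota(\Sigma)$, so it has dimension less than $1$. But it projects onto the arc, a contradiction.
\end{proof}

\subsection{Barcodes and critical points}

Let $E(\gamma)=\int_0^1|\dot\gamma|^2dt$ be the energy on the space of $H^1$ loops $\gamma:\mathbb R/\mathbb Z\to M$, and fix a field $\mathbb F$.

\begin{definition}\label{def:bar}(\cite{ggm})
Consider the barcode of the persistence module $H_*(\{\sqrt E<b\};\mathbb F)$, $b>0$. Let $b_\nu(T)$ be the number of bars of length greater than $\nu$ with left endpoint at most $T$. Then
$$
\hbar(g)=\lim_{\nu\to0}\limsup_{T\to\infty}\frac1T\log^+b_\nu(T).
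$$
\end{definition}

Taking homology relative to the constant loops only removes the direct summand $H_*(M;\mathbb F)$, and gives the same number. The following standard fact will be used to bound $b_\nu(T)$.

\begin{lemma}\label{lem:morse}
Let $F(\gamma)=E(\gamma)+f(\gamma(t_1),\gamma(t_2))$, where $t_1,t_2$ are fixed and $f$ is smooth with $0\le f\le\nu^2/16$. If the critical points of $F$ in $\{\sqrt F\le T+\nu\}$ are nondegenerate, then there are at least $b_\nu(T)$ of them.
\end{lemma}

\begin{proof}
We have $|\sqrt F-\sqrt E|\le\nu/4$. By the stability theorem for barcodes \cite{cdgo}, the bars of $\sqrt E$ longer than $\nu$ are matched with distinct bars of $\sqrt F$, and endpoints move by at most $\nu/3$. Like $E$, the functional $F$ satisfies the Palais--Smale condition. Each nondegenerate critical point attaches one cell to its sublevel sets, and so begins at most one bar.
\end{proof}

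\section{Proof of Main Theorem}

Fix $N$, $P_0$, $\rho$ and $h_0$ as in Lemma~\ref{lem:thin}, and fix $0<\theta<1$ with
\begin{equation}\label{eq:theta}
9n\sqrt\theta\le\varepsilon h_0.
\end{equation}
The metrics will depend on a large integer $L$. Until $L$ is fixed after Proposition~\ref{prop:three}, the letters $C$ and $c$ denote positive constants, changing from line to line, which do not depend on $L$, on $\lambda$ or on the trajectory.

We first build the scattering region. Use coordinates $(x,r,s,w)$ on $N\times\mathbb R\times\mathbb R^{n-4}\times\mathbb R$, where $s=(s_1,\dots,s_{n-4})$. Put
$$
m=\tfrac12\min P_0,\qquad \delta=m/8,\qquad Q=|s|^2+w^6,\qquad A=(r^2+Q)^{1/2}.
$$
We call $\mathcal B=\{A\le\delta\}$ the {\em core}.

\begin{lemma}\label{lem:potential}
There are $R\ge1$ and a smooth family of functions $P$ with values in $[m,\frac12]$, indexed by $\lambda\in[0,1]$, such that, with $S=\{|(r,s,w)|\le4R\}$:
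\begin{enumerate}
\item on $\mathcal B$ we have $P=P_0(x)+\frac13r^3+r\big(\rho(x)+\lambda+Q\big)+s_1w^3$;
\item $P=\frac12$ outside a compact subset of the interior of $S$;
\item $\partial_rP\ge0$ on $\{r\ge-1\}$, and $|\partial_wP|\le Cw^2$ everywhere;
\item there is a compact set $Z$, with $\mathcal B\subset Z\subset S\cap\{r>-1\}$, such that $\partial_rP\ge c$ on $Z\cap\{A\ge\delta/2\}$, and such that $2P$ times the flat metric has $\kappa<\theta$ outside $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a smooth function $\zeta$ with $0\le\zeta'\le1$, $\zeta(t)=t$ for $t\le\delta^2$, and $\zeta'(t)=0$ for $t\ge2\delta^2$. Set
$$
P_*=P_0+\tfrac13r^3+r\big(\rho+\lambda+\zeta(Q)\big)+s_1w^3\zeta'(Q).
$$
For $|r|\le2\delta$ we have $|P_*-P_0|\le7\delta$, and hence $m<P_*<\frac12$. Let $\omega\ge0$ be a smooth even function, equal to $1$ on $[-1,1]$, positive exactly on $(-2,2)$ and nonincreasing on $[0,\infty)$. Put
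$$
\chi=\omega(r/\delta),\qquad\beta=\omega(r/R)\,\omega(|s|/R)\,\omega(w/R),
$$
$$
P_1=\begin{cases}\chi P_*+(1-\chi)m,&r\le0,\\ \chi P_*+(1-\chi)/2,&r\ge0,\end{cases}
\qquad P=\beta P_1+(1-\beta)/2.
$$
Properties (1) and (2) are clear. For $|w|\le1$ the function $P$ depends smoothly on $w^3$, which gives the bound on $\partial_wP$. If $r\ge-1$ and $\partial_r\beta\ne0$, then $P_1=\frac12$. Also, the term of $\partial_rP_1$ containing $\chi'$ is nonnegative, because $m<P_*<\frac12$. Therefore
\begin{equation}\label{eq:convex}
\partial_rP\ge\beta\chi\,\big(r^2+\zeta(Q)\big)\qquad\text{for }r\ge-1,
\end{equation}
which proves (3).

At a point where $\beta\chi=0$, the $2$-jet of $P$ is that of $\frac12$ or of $\beta m+(1-\beta)/2$. There $\kappa=O(R^{-2})$, and we fix $R$ so that this is less than $\theta$. Let $Z$ be the union of $\mathcal B$ and the set of points where $\kappa\ge\theta$ for some $\lambda$. It is a compact subset of $\{\beta\chi>0\}$, so (4) follows from \eqref{eq:convex}.
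\end{proof}

Next we build the slow region. Let $a_0:\mathbb R\to[0,1]$ be smooth and nonincreasing, equal to $1$ for $z\le4$, to $e^{-1/(5-z)}$ just to the left of $5$, and to $0$ for $z\ge5$. Then
\begin{equation}\label{eq:flat}
|a_0'|\le Ca_0^{6/7}.
\end{equation}
The product of an $(n-1)$-torus and an interval embeds in $\mathbb R^n$. So we may embed the {\em tube} $N\times(\mathbb R/10\mathbb Z)^{n-3}\times[-4,6]$ in $M$, with coordinates $(x,r,s,z)$. Give it the metric
\begin{equation}\label{eq:tube}
|dx|^2+|ds|^2+dr^2+(dz-a\,dr)^2
\end{equation}
with $a=a_0(z)$, extend this metric to $M$, and multiply it by $L^2$. Call the result $\bar g$. For large $L$ it has $\kappa<\theta$. From now on we multiply the coordinates of the tube by $L$. Then $\bar g$ is given by \eqref{eq:tube} with $a=a_0(z/L)$, and $x$ ranges over the finite cover $\mathbb R^2/L\Gamma$ of $N$.

Put $w=z-r$. The region $\{|(r,s,w)|\le2L\}$ is embedded in the tube, and on it $\bar g=|dx|^2+dr^2+|ds|^2+dw^2$. For $L\ge4R$ we lift $P$, $S$, $Z$ and $\mathcal B$ to this region, keeping their names, and extend $P$ by $\frac12$. Define
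$$
g_\lambda=2P\bar g.
$$
Extend $X=\partial_r+a\,\partial_z$ from the tube to a smooth vector field on $M$, and let $\Xi(v)=g_\lambda(v,X)$. On the tube $\bar g(X,\cdot)=dr$. Hence $\Xi(v)=\dot r$ when $v$ is the $g_\lambda$-unit tangent vector of a trajectory in the tube.

In $S$, equation \eqref{eq:newton} reads $\ddot q=\nabla P$ in the coordinates $(x,r,s,w)$, and $|\dot q|\le1$. In the core this gives
\begin{equation}\label{eq:core}
\ddot r=A^2+\rho+\lambda,\qquad \ddot s_1=2rs_1+w^3,\qquad \ddot w=3s_1w^2+6rw^5.
\end{equation}
In particular $|\ddot w|\le9Aw^2$ there. Also $A$ is a $1$-Lipschitz function of time in the core, since $3w^2\le1$.

The next lemma takes the place of the uniform recurrence used in \cite{syz}. Put $c_0=\delta^3/10$.

\begin{lemma}\label{lem:exit}
There is $\tau_0$, independent of $L$ and $\lambda$, with the following property. Suppose that a trajectory lies in $\mathcal B$ for $-\tau\le t\le0$, where $\tau\ge\tau_0$, and that $A(0)=\delta$. Then it reaches $\partial S$ at a first positive time $t_*\le C$, it has $\dot r\ge c_0$ on $[0,t_*]$, and
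$$
|\dot w(t_*)|\le C\tau^{-7/3}.
$$
\end{lemma}

\begin{proof}
{\bf Step 1.} We bound $A$ by the test function method (compare \cite{mp}). For $0<T\le\tau$ let $I_T=[-3T/4,-T/4]$. Rescale a fixed bump function to obtain $0\le\psi\le1$, supported in $(-T,0)$ and equal to $1$ on $I_T$. Then $|(\psi^4)''|\le CT^{-2}\psi^2$. By \eqref{eq:core} and the Cauchy--Schwarz inequality,
$$
\int A^2\psi^4\le\int\ddot r\,\psi^4=\int r\,(\psi^4)''\le CT^{-3/2}\Big(\int A^2\psi^4\Big)^{1/2}.
$$
It follows that
\begin{equation}\label{eq:A}
\int_{I_T}A^2\le CT^{-3},\qquad\int_{I_T}A\le CT^{-1}.
\end{equation}
The intervals $I_T$ with $T=3^{-j}\tau\ge1$, $j\ge0$, cover $[-3\tau/4,-1]$. Summing over them gives
\begin{equation}\label{eq:total}
\int_{-3\tau/4}^0A\,dt\le C.
\end{equation}

\medskip\noindent
{\bf Step 2.} We bound $w$ on $I=I_\tau$. Let $W=\max_I|w|\le1$. At some point of $I$ we have $|\dot w|\le4W/\tau$, while $\int_I|\ddot w|\le CW^2/\tau$ by \eqref{eq:A}. So $|\dot w|\le CW/\tau$ on $I$. If $W>0$, there is therefore a subinterval of length $c\tau$ on which $w$ has constant sign and $|w|\ge W/2$. Take $0\le\varphi\le1$ supported in it, with $\int\varphi\ge c\tau$ and $|\ddot\varphi|\le C\tau^{-2}$. The second equation of \eqref{eq:core} gives
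$$
cW^3\tau\le\Big|\int w^3\varphi\Big|=\Big|\int s_1\ddot\varphi-2\int rs_1\varphi\Big|
\le C\tau^{-2}\int_IA+\int_IA^2\le C\tau^{-3}.
$$
Thus, for some constant $C_1$,
\begin{equation}\label{eq:middle}
|w|\le C_1\tau^{-4/3}\quad\text{and}\quad|\dot w|\le C_1\tau^{-7/3}\qquad\text{on }I.
\end{equation}

\medskip\noindent
{\bf Step 3.} We follow the trajectory out of $S$. Since $r$ is convex and $|r|\le\delta$ on $[-\tau,0]$, we have $\dot r(-\delta/2)\ge-4\delta/\tau$. On $[-\delta/2,0]$ we have $A\ge\delta/2$. Hence $\dot r(0)\ge\delta^3/8-4\delta/\tau\ge c_0$ if $\tau_0$ is large. By Lemma~\ref{lem:potential}(3), $\dot r$ does not decrease afterwards as long as the trajectory is in $S$. So $t_*\le5R/c_0$. We require $\tau_0\ge10R/c_0$.

The interval $[-\tau/2,t_*]$ has length at most $\tau$. On it $|\ddot w|\le b(t)w^2$, where $b=9A$ for $t\le0$ and $b=C$ for $t>0$. By \eqref{eq:total}, $\int b\le C_2$ for a constant $C_2$. Start from \eqref{eq:middle} at time $-\tau/2$. As long as $|w|\le4C_1\tau^{-4/3}$, we have
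$$
|\dot w|\le C_1\tau^{-7/3}+16C_2C_1^2\tau^{-8/3}\le2C_1\tau^{-7/3}
$$
if $\tau_0$ is large, and therefore $|w|\le3C_1\tau^{-4/3}$. By continuity these bounds hold up to time $t_*$.
\end{proof}

Now we show that the flat zero of $a$ turns this estimate into a delay.

\begin{lemma}\label{lem:delay}
After $\tau_0$ is increased, independently of $L$ and $\lambda$, there is a constant $c_1>0$ such that the following holds for all large $L$. A trajectory as in Lemma~\ref{lem:exit} stays in the tube with $\dot r\ge c_0/2$ for $0\le t\le c_1L\tau$, and it lies outside $S$ for $t_*<t\le c_1L\tau$.
\end{lemma}

\begin{proof}
Consider the geodesic of $\bar g$ with the same position and velocity at time $t_*$. It agrees with the trajectory as long as it avoids $S$. Put $\eta=\dot z-a\dot r$. The metric \eqref{eq:tube} has the first integrals
$$
\xi=\dot r-a\eta,\qquad e=\dot r^2+\eta^2-\xi^2=2a\xi\eta+(1+a^2)\eta^2,
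$$
and substitution gives
\begin{equation}\label{eq:z}
\dot z=a\xi+(1+a^2)\eta,\qquad\dot z^2=a^2\xi^2+(1+a^2)e.
\end{equation}
At time $t_*$ we have $a=1$ and $\eta=\dot w$. By Lemma~\ref{lem:exit}, if $\tau_0$ is large, then
$$
\tfrac34c_0\le\xi\le2,\qquad\dot z(t_*)\ge c_0/2,\qquad|e|\le C\tau^{-7/3}.
$$
Let $\sigma=C_3\tau^{-7/6}$, with the constant $C_3$ so large that $\sigma^2\xi^2\ge4|e|$. We may assume $\sigma\le\frac12$.

As long as $a\ge\sigma$, the second equation of \eqref{eq:z} shows that $\dot z$ does not vanish, and that $0<\dot z\le4a$. It also gives $|\dot z-a\xi|\le\sqrt{2|e|}$. So $|\eta|\le\sqrt{2|e|}$, and $\dot r=\xi+a\eta\ge c_0/2$ if $\tau_0$ is large. By \eqref{eq:flat},
$$
\frac d{dt}\,a^{-6/7}=\frac67\,a^{-13/7}\,\frac{|a_0'(z/L)|}L\,\dot z\le\frac CL.
$$
Hence $a\ge\sigma$ persists for a time at least $cL(\sigma^{-6/7}-1)\ge c_1L\tau$. During this time $z$ increases and stays below $5L$, so the geodesic stays in the tube.

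For the first $L$ units of time the geodesic is a straight line leaving the convex set $S$. After that $z\ge c_0L/2-6R>6R$, whereas $S\subset\{|z|\le6R\}$. So it does not return to $S$ during the delay.
\end{proof}

\begin{prop}\label{prop:three}
If $L$ is large enough, then for all $\lambda$ every unit speed geodesic $\gamma:[0,\ell]\to M$ of $g_\lambda$ satisfies at least one of the following:
\begin{enumerate}
\item[(i)] $\int_0^\ell\kappa\circ\gamma\le2\theta\ell+C$;
\item[(ii)] $\gamma$ is contained in $\mathcal B$;
\item[(iii)] $\Xi(\gamma'(\ell))-\Xi(\gamma'(0))\ge c_0/4$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume $2\delta/\tau_0\le c_0/4$. Suppose that (ii) and (iii) fail. Parameterize $\gamma$ as a trajectory on $[0,T]$, so that $T\le\ell/(2m)$. By a {\em visit} to a closed set we mean a component of the set of times in $[0,T]$ spent in it. A visit to $\mathcal B$ is {\em long} if it lasts at least $\tau_0$.

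We first bound the time spent in $Z$ outside long visits. Two visits to $S$ are separated by a time at least $L$, so there are at most $1+T/L$ of them. Within one visit to $S$ the set $\{t:r(t)>-1\}$ has at most two components. Indeed $r$ is convex on each component, so $r$ cannot equal $-1$ at both of its ends. As $|\dot r|\le1$, the integral of $\ddot r\ge0$ over this set is at most $4$. By Lemma~\ref{lem:potential}(4), the time spent in $Z\cap\{A\ge\delta/2\}$ during the visit to $S$ is at most $C$.

Since (ii) fails, every visit to $\mathcal B$ has an endpoint with $A=\delta$. If it reaches $\{A<\delta/2\}$, it increases $\dot r$ by at least $\delta^3/8$. So there are at most $32\delta^{-3}$ such visits within one visit to $S$. Altogether, the time spent in $Z$ outside long visits is at most $C(1+T/L)$.

Now let $[t_1,t_2]$ be a long visit, and let $\tau=t_2-t_1$. We claim that one of the intervals
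$$
D^-=[t_1-c_1L\tau,\,t_1],\qquad D^+=[t_2,\,t_2+c_1L\tau]
$$
lies in $[0,T]$. Suppose not. If $t_2<T$, then Lemma~\ref{lem:delay} gives $\dot r(T)\ge c_0/2$. If $t_2=T$, then convexity gives $\dot r(T)\ge-2\delta/\tau\ge-c_0/4$. Reversing time, $\dot r(0)\le-c_0/2$ if $t_1>0$, and $\dot r(0)\le c_0/4$ if $t_1=0$. We cannot have both $t_1=0$ and $t_2=T$, because (ii) fails. So (iii) holds, a contradiction.

Assign to each long visit one such interval. By Lemmas~\ref{lem:exit} and \ref{lem:delay}, and since $t_*<\tau_0$, no later long visit begins in an assigned interval $D^+$. Hence the assigned intervals $D^+$ are pairwise disjoint. The same is true of the assigned intervals $D^-$. So the long visits have total duration at most $2T/(c_1L)$.

Thus the length of $\gamma$ in $Z$ is at most $C(1+\ell/L)$. Since $\kappa\le C$ on $Z$ and $\kappa<\theta$ elsewhere, (i) holds for large $L$.
\end{proof}

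We now fix such an $L$, and allow constants to depend on it.

\begin{theorem}\label{thm:measures}
The flow of $g_0$ has an ergodic measure of entropy $h_0$, and each of its ergodic measures has entropy equal to $h_0$ or at most $3n\sqrt\theta$. For $\lambda>0$, each ergodic measure of $g_\lambda$ has entropy at most $3n\sqrt\theta$.
\end{theorem}

\begin{proof}
Let $K_\lambda$ be the set of unit vectors whose geodesics stay in $\mathcal B$ for all time. Along such a trajectory $r$ is bounded and convex, hence constant. By \eqref{eq:core}, $A=\rho=\lambda=0$. So $K_\lambda$ is empty for $\lambda>0$. If $\lambda=0$, then $P=P_0$ and $\nabla P=(\nabla P_0,0,0,0)$ wherever $A=\rho=0$. Hence $K_0$ is exactly the lift of $K_*$ to the finite cover $\mathbb R^2/L\Gamma$. Finite covers preserve entropy, so Lemma~\ref{lem:thin} shows that $K_0$ carries ergodic measures and that all of them have entropy $h_0$.

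Let $\mu$ be ergodic with $\mu(K_\lambda)=0$. The vectors based outside $\mathcal B$ then have positive measure. Choose among them a recurrent vector $v$ whose Birkhoff averages of $\kappa\circ\pi$ converge to $\int\kappa\circ\pi\,d\mu$. Take $\ell_j\to\infty$ with $\Phi_{\ell_j}v\to v$. For large $j$ the geodesic of length $\ell_j$ from $v$ satisfies neither (ii) nor (iii) of Proposition~\ref{prop:three}. Therefore $\int\kappa\circ\pi\,d\mu\le2\theta$. By Lemma~\ref{lem:jacobi}, all Lyapunov exponents of $\mu$ are at most $\frac32\sqrt\theta$. Ruelle's inequality \cite{rue} bounds the entropy by the sum of the positive exponents, and so by $3n\sqrt\theta$.
\end{proof}

For the barcode we average over a finite dimensional family of perturbations. This is the Crofton type argument of \cite{cgg,ggm}. We choose the perturbations with a sign, so that they create no critical loops in the core.

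\begin{theorem}\label{thm:barcode}
$\hbar(g_0)\le9n\sqrt\theta$.
\end{theorem}

\begin{proof}
All norms and gradients now refer to $g_0$.

\medskip\noindent
{\bf Step 1.} Choose positive smooth functions $f_1,\dots,f_k$ on $M$ whose differentials span every cotangent space, and such that $Xf_i>0$ on $S$. To get them, take $f_k$ equal to $r$ on $S$, add a large multiple of $f_k$ to each coordinate of an embedding of $M$ in Euclidean space, and then add constants. For $u'\in\mathbb R^k$ put $f_{u'}=\sum u_i'f_i$ and $V_{u'}(v)=v+\nabla f_{u'}(\pi v)$.

Fix $t_0>0$ so small that $3t_0$ is less than the injectivity radius, the $3t_0$-neighborhood of $\mathcal B$ lies in $S\cap\{r>-1\}$, and $\Xi$ changes by less than $c_0/4$ between unit vectors at distance at most $3t_0$. For $u=(u',u'')\in\mathbb R^{2k}$ define
$$
G_u=V_{u''}^{-1}\circ\Phi_{-t_0}\circ V_{u'}^{-1}:TM\to TM.
$$
At $u=0$, the image of $D_uG_u(v)$ is the sum of the vertical space at $\Phi_{-t_0}v$ and the image under $D\Phi_{-t_0}$ of the vertical space at $v$. For $|v|\le2$ these are transverse, because there are no conjugate points within time $t_0$. By compactness, $u\mapsto G_u(v)$ is a submersion, uniformly for $|v|\le2$ and small $u$.

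Fix $0<\nu<1$ and let $T$ be large. Parameterize loops by $\mathbb R/T\mathbb Z$, so that $E(\gamma)=T\int_0^T|\dot\gamma|^2dt$. For $u$ in the cube $U=(0,T^{-3})^{2k}$ put
$$
F_u(\gamma)=E(\gamma)+2T\big(f_{u'}(\gamma(0))+f_{u''}(\gamma(-t_0))\big).
$$
Then $0\le F_u-E\le CT^{-2}\le\nu^2/16$. The critical points of $F_u$ are the closed broken geodesics whose velocity jumps by $\nabla f_{u'}$ at time $0$ and by $\nabla f_{u''}$ at time $-t_0$. Through $v=\dot\gamma(0^+)$ they correspond to the solutions of
\begin{equation}\label{eq:crit}
\Phi_{T-t_0}(v)=G_u(v).
\end{equation}
The kernel of the Hessian consists of the periodic broken Jacobi fields that satisfy the linearized jump conditions. So a critical point is nondegenerate exactly when $D\Phi_{T-t_0}(v)-D_vG_u(v)$ is invertible. If $\sqrt{F_u(\gamma)}\le T+\nu$, then $|v|<2$.

\medskip\noindent
{\bf Step 2.} Let $\mathcal S$ be the set of solutions $(v,u)$ of \eqref{eq:crit} with $|v|<2$ and $u\in U$. We claim that on $\mathcal S$
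\begin{equation}\label{eq:growth}
\|D\Phi_{T-t_0}(v)\|\le Ce^{9\sqrt\theta\,T/2}.
\end{equation}
The geodesic $\gamma|_{[0,T-t_0]}$ has length $\ell\le2T$. By Lemma~\ref{lem:jacobi} it suffices to show that it satisfies (i) of Proposition~\ref{prop:three}, since then $\int|v|^2\kappa\,dt\le8\theta T+C$. This is clear if $\ell\le1$, so assume $|v|\ge1/T$.

Suppose that (ii) holds. Then the whole loop lies in $S\cap\{r>-1\}$. There $\Xi(\dot\gamma)$ is nondecreasing along geodesics, by Lemma~\ref{lem:potential}(3). At the corners it jumps by $Xf_{u'}>0$ and $Xf_{u''}>0$. This is impossible on a loop.

Next, by \eqref{eq:crit} the vectors $\Phi_{T-t_0}(v)$ and $\Phi_{-t_0}(v)$ are at distance $O(T^{-3})$. After division by $|v|$ they are at distance $O(T^{-2})$. So the initial and final unit tangent vectors are within $2t_0+O(T^{-2})\le3t_0$ of each other, and (iii) fails. This proves \eqref{eq:growth}.

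\medskip\noindent
{\bf Step 3.} By the submersion property, $\mathcal S$ is a manifold of dimension $2k$. Sard's theorem for the projection $\mathcal S\to U$ shows that for almost every $u$ all solutions with $|v|<2$ are nondegenerate. For such $u$ their number $\mathcal N(u)$ is at least $b_\nu(T)$, by Lemma~\ref{lem:morse}.

Let $U_v=\{u:(v,u)\in\mathcal S\}$. The area and coarea formulas for the two projections of $\mathcal S$ give
$$
\int_U\mathcal N(u)\,du=\int_{|v|<2}\int_{U_v}
\frac{|\det(D\Phi_{T-t_0}-D_vG_u)|}{\sqrt{\det\big(D_uG_u\,(D_uG_u)^*\big)}}\,d\mathcal H^{2k-2n}(u)\,dv,
$$
where $\mathcal H$ denotes Hausdorff measure. The maps $u\mapsto G_u(v)$ do not depend on $T$ and are uniformly submersive. So the denominator is bounded below, and $\|D_vG_u\|$ and the measure of $U_v$ are bounded above, independently of $T$. By \eqref{eq:growth},
$$
T^{-6k}\,b_\nu(T)\le Ce^{9n\sqrt\theta\,T}.
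$$
The theorem follows from Definition~\ref{def:bar}.
\end{proof}

\medskip
\noindent
{\bf Proof of Theorem~\ref{thm:main}.}\\
Replace $g_\lambda$ by $h_0^2g_\lambda$. This divides all the entropies by $h_0$. In view of \eqref{eq:theta}, statements (1) and (3) follow from Theorem~\ref{thm:measures} and the variational principle, and statement (2) follows from Theorem~\ref{thm:barcode}.
\hfill$\Box$

\medskip
\noindent
{\bf Final note.}\\
The construction needs two coordinates for $x$ and one each for $r$, $s_1$ and $w$. The coordinate $s_1$ is what raises the exponent in Lemma~\ref{lem:exit} above $2$. Dimensions three and four are not settled here. Nor do we know whether $\varepsilon$ can be replaced by $0$ on some manifold, or whether the metric can be real analytic.

\end{document}
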